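\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{stat}{Statement}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{rem}{Remark}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\cC}{{\cal C}}
\newcommand{\cE}{{\cal E}}
\newcommand{\cR}{{\cal R}}
\newcommand{\tL}{\tilde L}
\newcommand{\db}{\bar\partial}
\newcommand{\Wr}{\mathop{\mathrm{Wr}}}
\newcommand{\diag}{\mathop{\mathrm{diag}}}
\renewcommand{\Re}{\mathop{\mathrm{Re}}}
\renewcommand{\Im}{\mathop{\mathrm{Im}}}

\begin{document}

\centerline{\Large Global Soliton Flows of Operators with Poles}

\vspace{1cm}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\LARGE Abstract}. {\it We solve the Cauchy problem for the KdV equation, and for every Gelfand--Dickey flow of operators of any order, in the Grinevich--Novikov class of spectrally meromorphic operators. The initial operator may have infinitely many poles on the real line. It has to be bounded in a local sense, but it need not be finite-gap, decreasing, periodic, small or generic. For real coefficients the solution exists for all times, is unique, and depends continuously on the data. The same holds for complex coefficients under a growth condition on the first conserved densities. This condition is void for the Boussinesq equation and cannot be dropped for KdV. In particular, smooth solutions which blow up have a unique continuation in this class. Every singularity is modelled on a Schur polynomial.}

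\vspace{1cm}

{\LARGE {\bf The Main Constructions and Results}}

\vspace{0.3cm}

{\bf Soliton Equations and Operators with Poles}

\vspace{0.3cm}

Fix integers $n,m\ge2$. Consider operators on the real line
\begin{equation}\label{eq:L}
L=\partial^n+u_{n-2}\partial^{n-2}+\ldots+u_0,\qquad \partial=\partial_x,
\end{equation}
with complex coefficients, and the Gelfand--Dickey flow
\begin{equation}\label{eq:GD}
L_t=[A,L],\qquad A=(L^{m/n})_+ .
\end{equation}
For $L=\partial^2-u$ and $m=3$ this is the KdV equation $u_t=6uu_x-u_{xxx}$, up to a constant factor in the time. For $n=3$, $m=2$ the function $u=u_1$ satisfies the ``good'' Boussinesq equation $3u_{tt}+u_{xxxx}+2(u^2)_{xx}=0$.

Grinevich and Novikov \cite{GN1} singled out the singular Schr\"odinger operators whose eigenfunctions have nothing worse than poles. For the finite-gap ones they built a spectral theory in an indefinite metric and followed it along the KdV flow, which in that case is supplied by algebraic geometry. They proposed to extend the theory to infinite-gap potentials, and later passed to operators of any order \cite{GN2,GN3}. Novikov \cite{N} asked whether the idea of isospectral deformation extends to singular solutions. Outside the finite-gap class, the first question is whether the deformation exists at all. {\bf We prove that it exists for all times and is unique, for every $n$ and $m$.}

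Let us describe the class of operators. A {\it function with poles} is a quotient of two $C^\infty$ functions whose denominator has only zeros of finite order. An operator with such coefficients is {\it s-meromorphic} if near every point $x_*$, and for all but finitely many $\lambda$, the equation $L\psi=\lambda\psi$ has $n$ solutions
$$
(x-x_*)^{e}g(x),\qquad g\in C^\infty,\quad g(x_*)\ne0,
$$
with distinct integers $e$. For meromorphic coefficients this is the definition of \cite{GN2}: the local monodromy is entire in $\lambda$, so there are no exceptional values. For $L=\partial^2-u$ it then means \cite{DG,GN1} that
\begin{equation}\label{eq:DG}
u=\frac{k(k+1)}{y^2}+\sum_{i<k}c_iy^{2i}+O(y^{2k}),\qquad y=x-x_*,\quad k\in\ZZ_{\ge0}.
\end{equation}

A {\it chart} on an interval is a pair $(\tL,V)$. Here $\tL$ is an operator (\ref{eq:L}) with smooth coefficients, and $V$ is a finite-dimensional $\tL$-invariant space of smooth functions. For a basis $f_1,\ldots,f_N$ of $V$ form the Wronskians
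$$
\tau=\Wr(f_1,\ldots,f_N),\qquad Df=\Wr(f_1,\ldots,f_N,f)/\tau .
$$
The elements of $V$ solve $q(\tL)f=0$, where $q$ is the characteristic polynomial of $\tL|_V$. So at every point $V$ has a basis with finite orders of vanishing $d_1<\ldots<d_N$, and $\tau$ vanishes there exactly to order $\sum d_i-N(N-1)/2$. Since $D\tL$ annihilates $V$, there is a unique operator $L$ of the form (\ref{eq:L}) with
\begin{equation}\label{eq:chart}
LD=D\tL;\qquad\mbox{it has}\quad u_{n-2}=\tilde u_{n-2}+n(\log\tau)_{xx}.
\end{equation}
We say that the chart {\it represents} $L$. The poles of $L$ are exactly the zeros of $\tau$. All other points are called {\it regular}.

\begin{stat}\label{st:chart}
An operator is s-meromorphic if and only if it is represented by a chart near every point.
\end{stat}

We call $L$ {\it bounded} if, for some $\delta>0$, it has a chart on every interval of length $\delta$, such that $\dim V$, the eigenvalues of $\tL|_V$, and the coefficients of $\tL$ with each of their derivatives have bounds independent of the interval. The following operators are bounded:
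\begin{enumerate}
\item operators with coefficients in $C_b^\infty$ (all derivatives bounded), with $V=0$;
\item all periodic s-meromorphic operators;
\item s-meromorphic operators whose coefficients are $C_b^\infty$ outside a compact set.
\end{enumerate}

A chart on a rectangle in the $(x,t)$-plane is defined in the same way. Now $\tL$ is a smooth solution of (\ref{eq:GD}), and the elements of $V$ satisfy $f_t=\tilde Af$. A family $L(t)$ is a {\it bounded solution} on a time interval if over every compact subinterval it is represented on all squares of some size $\delta$ by charts with uniform bounds as above. It satisfies (\ref{eq:GD}) in the ordinary sense at regular points. The charts provide the matching across the poles: the solutions of the Lax system
\begin{equation}\label{eq:lax}
L\psi=\lambda\psi,\qquad\psi_t=A\psi
\end{equation}
have only poles there. Every classical solution with bounded derivatives is a bounded solution.

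For complex coefficients one more condition is needed. The equation $L\psi=z^n\psi$ has the formal solution
$$
\hat\psi(x,z)=\exp\Big(xz+\sum_{k\ge1}I_k(x)z^{-k}\Big),\qquad I_k'=h_k .
$$
The conserved densities $h_k$ are universal differential polynomials in the $u_i$ with real coefficients, and $h_1=-u_{n-2}/n$. In a chart we have
\begin{equation}\label{eq:formal}
D\hat{\tilde\psi}=z^N\hat\psi .
\end{equation}
Hence each $I_k$ is a function with poles, defined on the whole line up to a constant. A {\it net} is an increasing sequence $x_p$, $p\in\ZZ$, with gaps between two positive constants, such that the coefficients of $L$ and each of their derivatives are uniformly bounded on neighbourhoods of a fixed size of the $x_p$. Every bounded operator has a net. The condition, which does not depend on the net, is
\begin{equation}\tag{T}
\big|\Im\big(I_k(x_p)-I_k(x_{p'})\big)\big|\le C|x_p-x_{p'}|^{k/(m-1)},\qquad 1\le k\le m-2 .
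\end{equation}
{\bf It holds for every real operator, and it is void for $m=2$.} For periodic complex KdV potentials it says that the mean value is real. Conditions of this shape are known for linear dispersive equations, from the work of Tarama and Mizuhara (see \cite{Ta}).

\begin{thm}\label{th:main}
Let $L_0$ be a bounded s-meromorphic operator which is real or, more generally, satisfies {\rm(T)}.
\begin{enumerate}
\item Equation (\ref{eq:GD}) has a bounded solution $L(t)$, $t\in\RR$, with $L(0)=L_0$. All operators $L(t)$ satisfy {\rm(T)}.
\item Two bounded solutions on a time interval which agree at one time agree at all times. This part does not use {\rm(T)}.
\item Let $L_0^{(i)}$ satisfy the hypotheses with constants independent of $i$, and let $L_0^{(i)}\to L_0$ in $C^\infty_{loc}$ on a dense open set. Then the solutions converge in $C^\infty_{loc}$ on the set of regular points of $L$.
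\end{enumerate}
\end{thm}

\begin{cor}\label{cor:prop}
The flow preserves reality, periodicity, and the property that the coefficients tend to zero at infinity with all derivatives. In the periodic case it is isospectral: the characteristic polynomial of the monodromy matrix does not depend on $t$. For $C_b^\infty$ data the solution stays in $C_b^\infty$ for small $|t|$, and it extends every classical solution with bounded derivatives.
\end{cor}

The theorem is of interest for smooth data as well, because blow-up does occur for the real Boussinesq equation \cite{KL} and for complex KdV \cite{Bi}. {\bf Such a solution continues uniquely, as a solution with poles, for all later times.} The singularities can be listed. Define polynomials $P_d$ by
$$
\sum_{d\ge0}P_d(y,s)z^d=e^{yz+sz^m}.
$$
Consider sets of integers $0\le d_1<\ldots<d_N$ which, together with each element $d\ge n$, contain $d-n$. They encode the $n$-core partitions $\nu$, with $|\nu|=\sum d_i-N(N-1)/2$. The Wronskian $s_\nu(y,s)=\Wr(P_{d_1},\ldots,P_{d_N})$ is the corresponding Schur polynomial.

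\begin{thm}\label{th:sing}
Near every point $(x_*,t_*)$ of a bounded solution, $u_{n-2}$ is the sum of a smooth function and $n(\log\tau)_{xx}$, where $\tau$ is smooth and, for some $n$-core $\nu$,
$$
\tau=s_\nu(x-x_*,t-t_*)+O(\varrho^{|\nu|+1}),\qquad\varrho=|x-x_*|+|t-t_*|^{1/m}.
$$
This expansion may be differentiated. Every $n$-core occurs.
\end{thm}

For example, the Boussinesq solution with $\tau=x^2/2-t$ is smooth for $t<0$ and has two real poles for $t>0$. For real KdV no poles are born in this way. Let $l=\sum[(k+1)/2]$, where the sum is over the poles on the line, or on a period, and $k(k+1)$ is the leading coefficient as in (\ref{eq:DG}). By \cite{GN1} this is the number of negative squares of the indefinite metric.

\begin{cor}\label{cor:kdv}
For a real bounded solution of KdV the number $l$ does not depend on $t$. Poles with $k\ge2$ are isolated points of the $(x,t)$-plane.
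\end{cor}

Condition (T) cannot be removed from Theorem~\ref{th:main}.

\begin{stat}\label{st:sharp}
Let $v$ be real, smooth, $\pi$-periodic and not real analytic, and let $c\ne0$ be real. Then KdV has no bounded solution with initial value $v+ic$ on any interval $[0,T]$ or $[-T,0]$.
\end{stat}

Let us compare these results with earlier work. For $n=2$ and real potentials without poles, Kotani \cite{Ko} constructed global flows without decay assumptions. Zhang \cite{Zh} showed that enough bounded derivatives suffice, and \cite{KKZ} admits some unbounded potentials. The same method treats the nonlinear Schr\"odinger equation \cite{KWXZ}. These papers prove by positivity that $\tau$ never vanishes. We take three ideas from them: to keep the spectral data in strips so thin that the time exponent stays bounded, to obtain asymptotics near the strips by a contraction, and to get uniform bounds from compactness of the set of translates. In our setting there is no self-adjointness, and $\tau$ does vanish.

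Solutions with poles were known in special classes: the analytic class of Segal and Wilson \cite{SW}, which contains the finite-gap solutions; locally holomorphic solutions \cite{Do}; and decreasing KdV potentials with $k=1$ at all poles \cite{APP}. Complex periodic KdV solutions were studied by infinite-genus methods in \cite{MSS}. For $n\ge3$ the inverse spectral theory covers generic rapidly decreasing data \cite{BDT,CL} and small periodic Boussinesq data \cite{McK,BK}. We know of no earlier global theorem for large non-decreasing data of higher order, or for general singular data.

The proof of Theorem~\ref{th:main} has three steps.

1. We attach to $L_0$ a wave function which is not holomorphic in $z$. Its $\db$-derivative is rapidly decreasing and is supported in a disc and in thin strips (Appendix~2).

2. We solve the resulting $\db$-problem for all $(x,t)$, as in the dressing method of Zakharov and Manakov \cite{ZM}. Where it degenerates, a count of degrees in the manner of Sato and Segal--Wilson produces a chart (Appendix~3).

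3. We prove uniqueness by a Phragm\'en--Lindel\"of argument, of the kind used by Bennewitz \cite{Be} for the Borg--Marchenko theorem (Appendix~3).

\section*{Appendix~1. Charts and Nets}
\addtocounter{section}{1}
\setcounter{subsection}{0}

\subsection{Proof of Statement~\ref{st:chart}}

For $n=2$ this is the Darboux reduction used in \cite{DG,GN1}. Put $y=x-x_*$, and call a function {\it flat} if its Laurent series at $y=0$ vanishes. A finite-dimensional space of functions with poles which has no nonzero flat elements has a basis with distinct orders.

Suppose that $L$ has a chart and $\lambda$ is not an eigenvalue of $\tL|_V$. If $0\ne\varphi\in\ker(\tL-\lambda)$, then $D\varphi$ is not flat, because its numerator is the Wronskian of the invariant space $V+\CC\varphi$. Hence $L$ is s-meromorphic.

Conversely, let $L$ be s-meromorphic. Writing $L-\lambda$ as a quotient of Wronskians, we see that the functions $y^{n-k}u_k$ are smooth. Two facts follow. First, for any polynomial $q\ne0$, a flat solution of $q(L)g=0$ is zero, by Gronwall's inequality for a system $yY'=B(y)Y$ with bounded $B$. {\it So solutions continue through a pole in at most one way.} Second, the exponents $e_0<\ldots<e_{n-1}$ are the roots of the indicial polynomial $\iota$. They do not depend on $\lambda$, and their sum is $n(n-1)/2$.

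If $e_0\ge0$, the exponents are $0,\ldots,n-1$ and $L$ is smooth. Otherwise take a solution $\psi$ of $L\psi=\lambda_1\psi$ with exponent $e_0$, and put
$$
D_1=\partial-\psi'/\psi,\qquad L-\lambda_1=D_1'D_1,\qquad L_1-\lambda_1=D_1D_1' .
$$
For $\lambda\ne\lambda_1$ the operator $D_1$ takes non-flat eigenfunctions to non-flat ones, since $D_1'D_1$ acts on them as $\lambda-\lambda_1$. So $L_1$ is s-meromorphic. The identity $L_1D_1=D_1L$ gives $\iota_1(s-1)(s-e_0)=\iota(s)(s-n-e_0)$. The new exponents are therefore $e_1-1,\ldots,e_{n-1}-1$ and $e_0+n-1$. The sum of their squares is $\sum e_j^2+2ne_0<\sum e_j^2$. After finitely many steps we reach a smooth operator $\tL=L_k$.

Put $D=D_1'\cdots D_k'$ and $q=\prod(\lambda-\lambda_i)$. Then $LD=D\tL$ and $D_k\cdots D_1D=q(\tL)$. So every solution of $Df=0$ on $y>0$ extends to a smooth element of $\ker q(\tL)$. The function $Df$ is then flat and solves $q(L)g=0$, so it vanishes on both sides. These $f$ form the required space $V$. \qed

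\subsection{Transfer matrices}

By the {\it jet} of $\psi$ we mean the column $(\psi,\psi',\ldots,\psi^{(n-1)})^T$.

\begin{lem}\label{lem:transfer}
In a chart on a rectangle, $(\partial_t-A)D=D(\partial_t-\tilde A)$. Thus $L$ satisfies (\ref{eq:GD}) at regular points, and $D$ maps solutions $\varphi$ of the Lax system of $\tL$ to solutions of (\ref{eq:lax}). The matrix which carries the jet of $D\varphi$ from one regular point to another extends to an entire function of $\lambda$ of finite order. The last assertion also holds for charts on an interval.
\end{lem}

{\bf Proof.} The operator $D_t+D\tilde A$ annihilates $V$, so it equals $A'D$ with a differential operator $A'$. Since $D_tD^{-1}$ has negative order, $A'=(D\tilde AD^{-1})_+=(L^{m/n})_+$. This is the first identity.

At a regular point the map from the jet of $\varphi$ to the jet of $D\varphi$ is polynomial in $\lambda$. It is invertible unless $\lambda$ is an eigenvalue of $\tL|_V$. So the transfer matrix is meromorphic of finite order, with finitely many poles.

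Let $D\varphi_\lambda$ have a fixed jet at the first point. Near that point $D\varphi_\lambda$ solves a regular Cauchy problem, so it is entire in $\lambda$. Hence each coefficient $f$ of the principal part of $\varphi_\lambda$ at a pole $\lambda_0$ satisfies $Df=0$ near that point. It also satisfies $(\tL-\lambda_0)^kf=0$ for some $k$, and $f_t=\tilde Af$. By uniqueness for these linear equations, $f\in V$ on the whole chart. So $D\varphi_\lambda$ has no pole. \qed

\subsection{Compactness}

Consider charts with uniform bounds, translated to a common centre. Choose the bases of $V$ so that their vectors of $x$-derivatives of order less than $nN$ at the centre are orthonormal. The equations $q(\tL)f=0$ and $f_t=\tilde Af$ bound all derivatives of the basis. {\it So these charts form a precompact family in $C^\infty_{loc}$, and every limit is a chart.} In particular, no limit of the functions $\tau$ vanishes on an $x$-interval.

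\begin{lem}\label{lem:net}
A bounded operator has a net with gaps between $\delta/8$ and $\delta/2$, such that each $[x_p,x_{p+1}]$ lies in a chart with $|\tau|\ge c>0$ at both ends. For one or two bounded solutions and a time $t_0$, one such net serves for all $|t-t_0|\le\varepsilon$, with some $\varepsilon>0$. Condition {\rm(T)} does not depend on the net.
\end{lem}

{\bf Proof.} Use the charts centred at $p\delta/4+\delta/8$. Within distance $\delta/16$ of $p\delta/4$ there is a point $x_p$ at which the functions $\tau$ of the adjacent charts all have modulus at least $c$, with $c$ independent of $p$. Otherwise a product of limit functions would vanish on an interval. The bounds for derivatives extend this estimate to neighbourhoods of a fixed size in $x$ and $t$.

Conversely, let the coefficients of $L$ be uniformly bounded near some points lying in the central halves of charts. Then $|\tau|$ is bounded below at these points, since by (\ref{eq:chart}) a zero of a limit $\tau$ is a pole of the limit operator. By (\ref{eq:formal}), the increments of $I_k$ between such points at bounded distance are bounded. This proves the last assertion. \qed

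\section*{Appendix~2. The Direct Problem}
\addtocounter{section}{1}
\setcounter{subsection}{0}

\subsection{Notations}

Fix a bounded operator $L$ and a net as in Lemma~\ref{lem:net}, translated so that $x_0=0$. All constants below depend only on the constants in the hypotheses; in particular they do not depend on $p$. Put
$$
\omega=e^{2\pi i/n},\qquad\lambda=z^n,\qquad\sigma_j(z)=\Re(z-\omega^jz),\quad 1\le j\le n-1 .
$$
The sets $\sigma_j=0$ are distinct lines, on which $\arg z\in(\pi/n)\ZZ$. The inequality $|\cos k\alpha-\cos k\beta|\le k^2|\cos\alpha-\cos\beta|$ gives
\begin{equation}\label{eq:cheb}
|\Re(z^k-(\omega^jz)^k)|\le k^2|z|^{k-1}|\sigma_j(z)|,\qquad k\in\ZZ .
\end{equation}
Let $J\psi=(z^{-k}\psi^{(k)})_{0\le k<n}$ be the scaled jet, and let ${\bf1}=(1,\ldots,1)^T$. Denote by $\hat S(x,z)$ the formal matrix with columns $J\hat\psi(x,\omega^az)/\hat\psi(x,\omega^az)$, $0\le a<n$. It is a series in $1/z$ whose coefficients are differential polynomials in the $u_i$. Its leading term is $\Omega=(\omega^{ka})$. For an integer $M\ge2m$, let $S$ be its truncation after $z^{-M-1}$.

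Let $I_k^\flat$ be the piecewise linear function which agrees with $I_k$ on the net. Its derivative $c_k$ is bounded. Put
$$
\mu(x,z)=z+\sum_{k=1}^Mc_k(x)z^{-k},\qquad\Lambda(x,z)=\diag\big(\mu(x,\omega^az)\big).
$$

\subsection{Reduction to a system without poles}

\begin{lem}\label{lem:normal}
For $|z|\ge R_M$ the solutions of $L\psi=z^n\psi$ correspond, linearly and holomorphically in $z$, to the continuous solutions of a system on $\RR$ with piecewise continuous coefficients,
$$
\eta'=(\Lambda+E)\eta,\qquad|E(x,z)|\le C_M|z|^{-M}.
$$
Here $J\psi=S\eta$ at the points of the net, and $J\psi=(\Omega+O(1/z))\eta$ at every regular point.
\end{lem}

{\bf Proof.} On $[x_p,x_{p+1}]$ write $\psi=D\varphi$ and $J\varphi=\tilde S\xi$; the tilde refers to $\tL$. The formal solutions diagonalize the equation for $J\varphi$, and the coefficients of that equation are $O(z)$. Hence
$$
\xi'=\Big(\diag\big(\zeta_a+\sum_{k\le M}\tilde h_k\zeta_a^{-k}\big)+O(z^{-M-1})\Big)\xi,\qquad\zeta_a=\omega^az .
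$$
At a regular point $J\psi=z^NG\,J\varphi$, where $G$ is a polynomial in $1/z$. By (\ref{eq:formal}),
$$
z^NG\tilde S=(I+O(z^{-M-1}))SH,\qquad H=\diag\Big(\zeta_a^N\exp\sum_{k\le M}(I_k-\tilde I_k)\zeta_a^{-k}\Big).
$$
At the ends of the interval this is uniform in $p$, because $|\tau|\ge c$ there.

Let $H^\flat$ be $H$ with $I_k$ replaced by $I_k^\flat$, and put $\eta=H^\flat\xi$. Then $\eta'=(\Lambda+O(z^{-M-1}))\eta$. At both ends $J\psi=(I+O(z^{-M-1}))S\eta$. Finally multiply $\eta$ by a matrix $I+O(z^{-M-1})$, linear in $x$, chosen so that $J\psi=S\eta$ holds exactly at both ends. This changes the system by $O(z^{-M})$ and makes $\eta$ continuous on $\RR$. \qed

The next lemma is a standard tool in the theory of dichotomies; compare \cite{Co}.

\begin{lem}\label{lem:split}
Consider $\eta'=(\Lambda+E)\eta$ on $\RR$ with $\Lambda=\diag(\Lambda_a)$. Divide the indices into two groups. Suppose that for each pair $a,b$ from different groups, and for a sign depending only on the pair,
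$$
\pm\Re\int_x^y(\Lambda_a-\Lambda_b)\ge\gamma(y-x)-C_0\qquad\mbox{for all }x<y .
$$
If $\|E\|_\infty/\gamma$ is small enough in terms of $n$ and $C_0$, there is a substitution $\eta=(I+Q)\xi$, with $\|Q\|_\infty\le C\|E\|_\infty/\gamma$, which gives $\xi'=(\Lambda+E_1)\xi$. Here $E_1$ is block diagonal and $\|E_1\|_\infty\le C\|E\|_\infty$. Holomorphic dependence on a parameter is preserved.
\end{lem}

{\bf Proof.} Look for $Q$ with zero diagonal blocks, and let $E_1$ be the block diagonal part of $E(I+Q)$. We need
$$
Q'-[\Lambda,Q]=E(I+Q)-(I+Q)E_1 .
$$
The right side has zero diagonal blocks. Invert the left side entry by entry, integrating from $+\infty$ or $-\infty$ according to the sign. This inverse has norm at most $Ce^{C_0}/\gamma$ on bounded functions. So the equation is a contraction on the ball $\|Q\|_\infty\le1$. Its iterates are holomorphic in the parameter. \qed

\subsection{Lines and planes of solutions}

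For constants $B,R$ define the overlapping regions
$$
Z_0=\{|z|>R,\ |\sigma_j|>B|z|^{1-m}\mbox{ for all }j\},\qquad Z_j=\{|z|>R,\ |\sigma_j|<1\}.
$$
Let $\cE(z)$ be the space of solutions of $L\psi=z^n\psi$ such that
$$
J\psi(x_p)=O\big(\exp(x_p\Re z+2|x_p|)\big),\qquad p\to\pm\infty .
$$

\begin{lem}\label{lem:lines}
Assume {\rm(T)}. For suitable $B,R$ there are holomorphic families of lines $\ell(z)$, $z\in Z_0$, and planes $F(z)$, $z\in Z_j$, of solutions, with the following properties.
\begin{enumerate}
\item[(a)] On $Z_j$ we have $F(z)=\cE(z)=F(\omega^jz)$. On $Z_0\cap Z_j$ we have $\ell(z)\subset F(z)$. If all $|\sigma_j|\ge5$, then $\ell(z)=\cE(z)$.
\item[(b)] For $0\ne\psi\in\ell(z)$, the vector $J\psi(x_p)/\psi(x_p)$ has the first column of $\hat S(x_p,z)$ as its asymptotic series, uniformly on $Z_0$.
\item[(c)] An element of $F(z)$ is determined by $(\psi(x_p),\psi'(x_p)/z)$, and $J\psi(x_p)$ is bounded by a constant times the norm of this pair.
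\item[(d)] Let $\psi(x_p)=1$. Suppose that $\psi\in\ell(z)$, or that $\psi\in F(z)$ and $\psi'(x_p)=z+O(1)$. Then $J\psi(x)=e^{(x-x_p)z}({\bf1}+O(1/z))$ at every regular point $x$.
\end{enumerate}
Without {\rm(T)}, the assertions about $\ell(z)$ alone hold where all $|\sigma_j|\ge5$.
\end{lem}

{\bf Proof.} Put $\rho=|z|$, $s=y-x>0$ and $C_k=\int_x^yc_k$. We estimate
$$
X=\Re\int_x^y\big(\mu(\cdot,z)-\mu(\cdot,\omega^jz)\big)-\sigma_js .
$$
By (\ref{eq:cheb}), the terms containing $\Re C_k$ contribute at most $|\sigma_j|s/4$ once $\rho\ge R_M$. For $k\le m-2$, condition (T) gives
$$
\rho^{-k}|\Im C_k|\le C\big(\rho^{1-m}(1+s)\big)^{k/(m-1)}\le C(2+\rho^{1-m}s).
$$
The terms containing $\Im C_k$ with $k\ge m-1$ contribute at most $C\rho^{1-m}s$. Here $C$ does not depend on $M$ if $R_M$ is large. Thus
$$
|X|\le|\sigma_j|s/4+C_0(1+\rho^{1-m}s),
$$
with $C_0$ independent of $M$. Take $B=4C_0$. Then Lemma~\ref{lem:split} applies on $Z_0$, with first group $\{0\}$ and $\gamma=B\rho^{1-m}/2$. It gives $Q=O(z^{m-1-M})$. Where all $|\sigma_j|\ge5$, the trivial estimate $\mu=z+O(1/z)$ is enough and (T) is not needed. On $Z_j$ the other $|\sigma_b|$ are at least $c|z|$, so Lemma~\ref{lem:split} applies with first group $\{0,j\}$.

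Let $\ell(z)$ and $F(z)$ consist of the solutions for which $\xi$ lies in the first block, say with $M=2m$. As $z\to\infty$, the elements of $\ell(z)$ are $O(\exp(x\Re z+o(1)|x|))$ on the net. Those of $F(z)$ obey the same bound with $x\Re z$ replaced by the larger of $x\Re z$ and $x\Re\omega^jz$.

Now suppose that $|\sigma_b|\ge5$ for all indices $b$ of the second group. Then $e^{-xz}$ times the second block of $\xi$ solves a small perturbation of a constant diagonal system whose exponents have real parts of modulus at least $5$. Such a system has no nonzero solution which is $O(e^{2|x|})$: its integral form is a contraction in the corresponding weighted norm. This identifies $\cE(z)$. Since $z\in Z_j$ implies $\omega^jz\in Z_{n-j}$, we obtain (a).

The lines built with two different values of $M$ agree where all $|\sigma_j|\ge5$, by (a). By analytic continuation they agree for all large $z\in Z_0$. Since $J\psi=S(I+Q)\xi$ on the net and $M$ is arbitrary, (b) follows.

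The scaled jets of $F(z)$ at $x_p$ are spanned by the columns $0$ and $j$ of $\Omega+O(1/z)$. The upper $2\times2$ minor of these columns tends to $\omega^j-1\ne0$. This gives (c).

In (d) we have $\xi(x_p)=(1,0,\ldots,0)^T+O(1/z)$. The first block of the system is $z+O(1/z)$, or $\diag(z,\omega^jz)+O(1/z)$ with $|\sigma_j|<1$. Integrate over a bounded interval and apply Lemma~\ref{lem:normal}. \qed

\subsection{The spectral data}

Fix a base point $x_p$. On $Z_0$ let $b_0(z)=\psi'(x_p)/\psi(x_p)$, where $\psi\in\ell(z)$. Put
$$
b_1(z)=z+\sum_{k\ge1}h_k(x_p)z^{-k}\beta(|z|/T_k).
$$
Here $\beta$ is smooth, vanishes on $[0,1]$ and equals $1$ on $[2,\infty)$. The numbers $T_k$ grow fast enough and are independent of $p$. Then $\db b_1=O(z^{-\infty})$, and $b_1-b_0=O(z^{-\infty})$ on $Z_0$ by Lemma~\ref{lem:lines}(b).

Let $\kappa$ be a smooth cut-off function with polynomially bounded derivatives. It equals $1$ where some $|\sigma_j|\le2B|z|^{1-m}$, and $0$ where all $|\sigma_j|\ge3B|z|^{1-m}$. Put $b=\kappa b_1+(1-\kappa)b_0$. Then $\db b=O(z^{-\infty})$, and $\db b$ is supported in $\mathop{\rm supp}\kappa$.

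For large $z$ define a solution $\psi^p(\cdot,z)$ with $\psi^p(x_p,z)=1$ as follows. Outside $\mathop{\rm supp}\kappa$ it lies in $\ell(z)$. On $Z_j$ it is the element of $F(z)$ with derivative $b(z)$ at $x_p$. By Lemma~\ref{lem:lines}(a) the two definitions agree where both apply.

Let $Y^p(z)$ be the jet of $\psi^p$ at $x_p$. Its components are $z^k(1+O(1/z))$. Using a radial cut-off in a large annulus $R_1\le|z|\le2R_1$, join $Y^p$ to the vector $(1,z,\ldots,z^{n-1})^T$ in the disc $|z|\le R_1$. We keep the names $Y^p$ and $\psi^p$ for the modified jet and the corresponding solution, now defined for all $z\in\CC$.

The vectors $Y^p(\omega^jz)$, $0\le j<n$, form a basis for $z\ne0$. So there are unique functions $r^p_j$, equal to zero for $|z|<R_1$, such that $Y^p$ satisfies
\begin{equation}\label{eq:dbar}
\db\psi(z)=\sum_{j=0}^{n-1}r_j(z)\psi(\omega^jz)
\end{equation}
with $r=r^p$. For large $z$, the vector $\db Y^p$ vanishes outside $\mathop{\rm supp}\kappa$. On $Z_j$ it equals $\db b$ times the jet of the element of $F(z)$ with $\psi(x_p)=0$, $\psi'(x_p)=1$. This plane is spanned by $\psi^p(\cdot,z)$ and $\psi^p(\cdot,\omega^jz)$, so only $r_0^p$ and $r_j^p$ can be nonzero there.

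Put $\Sigma_j=\{|z|\le2R_1\}\cup\{|\sigma_j|\le3B|z|^{1-m}\}$. Call data $r$ {\it admissible} if the $r_j$ are continuous, are $O(z^{-\infty})$, vanish for $|z|<R_1$, and satisfy
$$
\mathop{\rm supp}r_j\subset\Sigma_j\quad(j\ge1),\qquad\mathop{\rm supp}r_0\subset\bigcup_{j\ge1}\Sigma_j .
$$
We give them the topology of the norms $\sup(1+|z|)^k|r|$.

\begin{lem}\label{lem:data}
The data $r^p$, $p\in\ZZ$, lie in a compact set of admissible data. At every regular point $x$, the function $\psi^p$ and its $x$-derivatives satisfy (\ref{eq:dbar}) with $r=r^p$, and
$$
\partial^k\psi^p(x,z)=z^ke^{(x-x_p)z}(1+O(1/z)),\qquad0\le k<n .
$$
For large $z$,
\begin{equation}\label{eq:change}
e^{x_pz}\psi^p(\cdot,z)=\sum_j\gamma_j(z)\psi^0(\cdot,\omega^jz),\qquad\gamma_j=\delta_{j0}+O(1/z),
\end{equation}
where $\gamma_j=0$ outside $\Sigma_j$ for $j\ge1$.
\end{lem}

{\bf Proof.} The decay estimates are uniform in $p$. Cauchy's inequalities for the holomorphic ingredients give equicontinuity on compact sets. Hence the compactness.

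The jet of $\psi^p$ at $x$ is $Y^p(z)$ multiplied by an entire matrix function of $z^n$ (Lemma~\ref{lem:transfer}). So it satisfies (\ref{eq:dbar}). The asymptotics is Lemma~\ref{lem:lines}(d).

Finally, $\psi^p$ and $\psi^0$ both lie in $\ell(z)$ outside the strips, and in $F(z)$ inside them. Comparing their scaled jets at $x=0$ gives (\ref{eq:change}). \qed

\section*{Appendix~3. Proof of Theorem~\ref{th:main}}
\addtocounter{section}{1}
\setcounter{subsection}{0}

\subsection{The $\db$-problem}

Let $r$ be admissible, and put $\theta(z)=xz+tz^m$ with real $x,t$. By (\ref{eq:cheb}),
\begin{equation}\label{eq:bdd}
\Re\big(\theta(\omega^jz)-\theta(z)\big)\ \mbox{ is bounded on }\Sigma_j,
\end{equation}
locally uniformly in $(x,t)$. The width of the strips was chosen for this purpose.

For $\chi=\psi e^{-\theta}$, equation (\ref{eq:dbar}) becomes $\db\chi=\cR\chi$, where
$$
(\cR\chi)(z)=\sum_jr_j(z)e^{\theta(\omega^jz)-\theta(z)}\chi(\omega^jz).
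$$
The coefficients of $\cR$ and all their $(x,t)$-derivatives are $O(z^{-\infty})$. Let
$$
\cC f(z)=\frac1\pi\int\frac{f(w)}{z-w}\,d^2w .
$$
The operator $K=\cC\cR$ is compact on the space $C_0(\CC)$ of continuous functions vanishing at infinity. It depends smoothly on $(x,t)$, and it depends continuously on $r$ together with these derivatives.

Let $W=W(r,x,t)$ be the space of continuous solutions of (\ref{eq:dbar}) for which $\chi$ has polynomial growth. It is invariant under multiplication by $z^n$. By Liouville's theorem, $\chi$ is the sum of a polynomial and $\cC\cR\chi$. Expanding the Cauchy kernel, we see that $\chi$ has an asymptotic Laurent series at infinity.

Let $W_N$ be the subspace on which $\chi=O(z^{N-1})$. Then $W_0\cong\ker(I-K)$ has finite dimension. If the series of $\chi$ vanishes, all the functions $z^{nk}\psi$ belong to $W_0$, and so $\psi=0$. Thus {\it every nonzero element of $W$ has a degree}, namely the leading exponent of $\chi$.

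\begin{lem}\label{lem:degree}
(a) We have $\dim W_N=N$ for all large $N$.

(b) Suppose that $W$ contains elements $\psi_0,\ldots,\psi_{n-1}$ of degrees $0,\ldots,n-1$. Then $W_0=0$, and $\det(\psi_k(\omega^jz))\ne0$ for $z\ne0$.
\end{lem}

{\bf Proof.} For $N\ge0$ the space $W_N$ is the kernel of the map
$$
(\mbox{polynomials of degree}<N)\oplus C_0(\CC)\to C_0(\CC),\qquad(P,\chi_0)\mapsto\chi_0-K\chi_0-KP .
$$
This map has index $N$, so $\dim W_N\ge N$. On the other hand, $\dim W_N$ is the number of degrees less than $N$. The set of degrees is bounded below and invariant under adding $n$. It must therefore meet every residue class $k$ modulo $n$, $0\le k<n$. If $s_k$ is its least element in that class, then for large $N$
\begin{equation}\label{eq:count}
\dim W_N=N-\frac1n\sum_k(s_k-k).
\end{equation}

Take elements $\psi_k$ of degrees $s_k$, and put $\Delta(z)=\det(\chi_k(\omega^jz))$. The matrix $(\chi_k(\omega^jz))$ solves a linear $\db$-system with trace $\alpha(z)=\sum_j\bar\omega^jr_0(\omega^jz)$. Hence $\Delta e^{-\cC\alpha}$ is entire. At infinity it is asymptotic to $cz^{\sum s_k}$, and $c\ne0$ because the numbers $\omega^{s_k}$ are distinct. At $z=0$ it vanishes to order at least $0+1+\ldots+(n-1)$, because the $\psi_k$ are holomorphic there. Therefore $\sum s_k\ge\sum k$. With (\ref{eq:count}) this proves (a).

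In (b) we have $s_k\le k$, and so $s_k=k$. There are no negative degrees, and $\Delta e^{-\cC\alpha}=cz^{n(n-1)/2}$. \qed

Call $(x,t)$ {\it nondegenerate} if $W_0=0$, that is, if $I-K$ is invertible. This condition is open in $(r,x,t)$. At such points there is a unique {\it normalized} solution
$$
\psi=e^\theta\chi,\qquad\chi=1+(I-K)^{-1}K1\sim1+\sum_{k\ge1}w_k(x,t)z^{-k}.
$$
It is smooth in $(x,t)$. The $w_k$ are moments of $\cR\chi$, so the series may be differentiated. The $(x,t)$-derivatives of $\psi$ belong to $W$, because (\ref{eq:dbar}) does not involve $x$ or $t$.

Put ${\cal S}=1+\sum w_k\partial^{-k}$, and let $L=({\cal S}\partial^n{\cal S}^{-1})_+$ and $A=({\cal S}\partial^m{\cal S}^{-1})_+$. Then $L\psi-z^n\psi$ and $\psi_t-A\psi$ belong to $W_0$, so they vanish. Consequently $L={\cal S}\partial^n{\cal S}^{-1}$, $A=(L^{m/n})_+$, and (\ref{eq:GD}) holds. We denote this operator by $L[r](x,t)$.

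\subsection{Charts at the degenerate points}

\begin{lem}\label{lem:reg}
Every triple $(r_*,x_*,t_*)$ has a neighbourhood in which $L[r]$ is represented by a chart, with bounds independent of $r$. The points with $\tau\ne0$ are nondegenerate.
\end{lem}

{\bf Proof.} Take $N$ with $\dim W_N=N$ at the given triple. Fix a ray with $\arg z\notin(\pi/n)\ZZ$. Far out on this ray, all the rotations $\omega^jz$ avoid the sets $\Sigma_i$. A nonzero element of $W$ has a degree, so it does not vanish for large $z$. We can therefore choose, one after another, distinct points $a_1,\ldots,a_N$ on that part of the ray such that no nonzero element of $W_N$ vanishes at all of them. Put
$$
g(z)=\prod_i(z-a_i),\qquad\tilde r_j(z)=r_j(z)\,g(\omega^jz)/g(z).
$$
These data are admissible. If $\tilde\psi\in W_0(\tilde r)$, then $g\tilde\psi$ lies in $W_N(r)$ and vanishes at the $a_i$. So the given point is nondegenerate for $\tilde r_*$, and the same is true for all nearby triples.

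Let $\tilde\psi$ be the normalized solution for $\tilde r$, and let $\tL=L[\tilde r]$. Let $V$ be spanned by the functions
$$
\tilde\psi(x,t,\omega^ja_i),\qquad1\le i\le N,\quad1\le j\le n-1 .
$$
For each $i$ they are independent, by Lemma~\ref{lem:degree}(b) applied to the derivatives $\partial^k\tilde\psi$. The eigenvalues $a_i^n$ are distinct. Thus $(\tL,V)$ is a chart with $\dim V=N(n-1)$, and its bounds are locally uniform in $r$. Where $\tau\ne0$, put
$$
\psi(z)=\frac{g(z)\,D\tilde\psi(z)}{\prod_i(z^n-a_i^n)} .
$$
The numerator is holomorphic near the roots of the denominator and vanishes at all of them. So $\psi$ is a continuous solution of (\ref{eq:dbar}) with data $r$. Its degree is $N+N(n-1)-Nn=0$, with leading coefficient $1$, and $\partial^k\psi$ has degree $k$. By Lemma~\ref{lem:degree}(b) the point is nondegenerate for $r$, and $\psi$ is the normalized solution. Finally, $L[r]D\tilde\psi=z^nD\tilde\psi=D\tL\tilde\psi$ for all $z$. Hence $L[r]D=D\tL$. \qed

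\subsection{Existence}

Apply Appendix~2 to $L_0$, and put $L=L[r^0]$. By Lemma~\ref{lem:reg} it is represented by a chart near every point of $\RR^2$.

Let $x$ be a regular point of $L_0$. By Lemma~\ref{lem:data}, the derivatives $\partial^k\psi^0(x,z)$, $k<n$, are elements of $W(r^0,x,0)$ of degrees $k$. By Lemma~\ref{lem:degree}(b), the point $(x,0)$ is nondegenerate and $\psi^0$ is the normalized solution. Hence $L(0)=L_0$.

To prove that $L$ is bounded, we show that
\begin{equation}\label{eq:base}
L(x,t)=L[r^p](x-x_p,t)
\end{equation}
at points which are nondegenerate for both problems. Let $\psi$ be the normalized solution for $r^0$. Define a row $f$ by the equations $\psi(\omega^jz)=f\,Y^0(\omega^jz)$, $0\le j<n$. It is invariant under $z\mapsto\omega z$. It is holomorphic for $z\ne0$, since $\psi$ and $Y^0$ satisfy the same equation (\ref{eq:dbar}). Near $z=0$ it consists of the coefficients of the decomposition $\psi=\sum_kz^kf_k(z^n)$. Thus $f$ is an entire function of $\lambda=z^n$.

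Let $\Phi(\lambda)$ be the transfer matrix of $L_0$ from $x_p$ to $0$, and put $\psi^*=f\,\Phi\,Y^p$. This function solves (\ref{eq:dbar}) with data $r^p$. By (\ref{eq:change}) and (\ref{eq:bdd}), for large $z$
$$
e^{x_pz}\psi^*(x,t,z)=\sum_j\gamma_j(z)\psi(x,t,\omega^jz)=e^{\theta(z)}(1+O(1/z)).
$$
So $\psi^*$ is the normalized solution for $r^p$ at $(x-x_p,t)$. The same formula shows that $L\psi^*=z^n\psi^*$. This proves (\ref{eq:base}).

The triples $(r^p,x-x_p,t)$ with $|x-x_p|\le\delta$ and $|t|\le T$ lie in a compact set. Cover this set by finitely many of the neighbourhoods in Lemma~\ref{lem:reg}. By (\ref{eq:base}) we obtain charts for $L$ on squares of a fixed size, with uniform bounds. So $L$ is a bounded solution.

It remains to check (T) for $L(t)$. Write $A\hat\psi/\hat\psi=z^m+\sum_{k\ge1}g_kz^{-k}$. The $g_k$ are differential polynomials, and $\partial_th_k=\partial_xg_k$. In a chart, $\partial_tI_k-g_k$ is a function with poles whose $x$-derivative vanishes, so it is constant in $x$. On a net as in Lemma~\ref{lem:net} we get
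$$
\partial_t\big(I_k(x_p)-I_k(x_{p'})\big)=g_k(x_p)-g_k(x_{p'})=O(1),\qquad|t-t_0|\le\varepsilon .
$$
Hence (T) propagates to all times.

\subsection{Uniqueness}

Let $L_1,L_2$ be bounded solutions. The set of times at which they agree is closed. We show that it is open. Suppose that they agree at $t=0$. Take a common net for $|t|\le\varepsilon$, with $x_0=0$. Fix a ray with $\arg z\notin(\pi/n)\ZZ$. Far out on this ray and on its rotations, all $|\sigma_j|\ge5$.

Take $\psi\in\ell(z)$ at $t=0$, with $\psi(0)=1$. In each rectangle $[x_p,x_{p+1}]\times[-\varepsilon,\varepsilon]$ it extends to a solution of the Lax system of $L_i$, by Lemma~\ref{lem:transfer}. These extensions fit together, because on a common side $x=x_p$ their jets solve the same linear equation in $t$. For fixed $z$, the coefficients of this equation are bounded uniformly in $p$. So the growth condition defining $\cE(z)$ is preserved. By Lemma~\ref{lem:lines}(a), $\psi(\cdot,t)$ lies in the line $\ell(z)$ of $L_i(t)$ for all $|t|\le\varepsilon$.

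Modulo $L_i-\lambda$, the quantity $A\psi$ is a combination of the components of the jet, with coefficients polynomial in $\lambda$. So Lemma~\ref{lem:lines}(b) gives $\psi_t/\psi=z^m+O(1/z)$ at $x=0$, uniformly in $t$. By Lemma~\ref{lem:lines}(d), at every regular point
$$
J\psi(x,t)=e^{\theta(z)}({\bf1}+O(1/z)).
$$
Let $\Psi_i$ be the matrix of the jets of the $n$ solutions obtained in this way from $z,\omega z,\ldots,\omega^{n-1}z$. Then
$$
\Psi_i(x,t)=\diag(z^k)\,(\Omega+O(1/z))\,\diag\big(e^{\theta(\omega^az)}\big),\qquad\Psi_1(0,0)=\Psi_2(0,0).
$$
Let $(x,t)$ be regular for both solutions, and let $\Phi_i(\lambda)$ be the transfer matrices from $(0,0)$ to $(x,t)$. Along the ray,
$$
\Phi_1\Phi_2^{-1}=\Psi_1\Psi_2^{-1}=\diag(z^k)\,(I+O(1/z))\,\diag(z^{-k}).
$$
So the first row of $\Phi_1\Phi_2^{-1}$ tends to $(1,0,\ldots,0)$ along every nonreal ray of the $\lambda$-plane. By Lemma~\ref{lem:transfer} this row is entire of finite order. The Phragm\'en--Lindel\"of theorem, applied in narrow sectors, shows that it is bounded. Hence it equals $(1,0,\ldots,0)$.

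Thus $\Phi_1$ and $\Phi_2$ have the same first row. This means that $L_1(t)$ and $L_2(t)$ have the same eigenfunctions, and so they coincide for $|t|\le\varepsilon$.

\subsection{Continuous dependence}

Under the assumptions of part 3, the data $r^p$ of all the operators $L_0^{(i)}$ lie in one compact set. So the solutions have charts with bounds independent of $i$. Every subsequence has a further subsequence along which the charts converge on each square of a countable cover. The limit charts represent a bounded solution with initial value $L_0$. By uniqueness it is $L$. The operators converge in $C^\infty_{loc}$ wherever the limit $\tau$ is nonzero, that is, at the regular points of $L$. This completes the proof of Theorem~\ref{th:main}. \qed

\section*{Appendix~4. Singularities and Further Properties}
\addtocounter{section}{1}
\setcounter{subsection}{0}

\subsection{Proof of Corollary~\ref{cor:prop}}

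Complex conjugation and translation take bounded solutions to bounded solutions. So uniqueness gives the preservation of reality and periodicity. For decay, apply part 3 of Theorem~\ref{th:main} to translates of $L_0$, which converge to $\partial^n$.

In the periodic case the monodromy matrices at nearby times are conjugate, by the transfer matrix along a vertical segment without poles.

For $C_b^\infty$ data, the proof of Lemma~\ref{lem:net} shows that $|\tau|\ge c$ at $t=0$ on the central halves of all charts. This bound persists for small $|t|$. The last assertion follows from uniqueness. \qed

\subsection{Proof of Theorem~\ref{th:sing}}

For the analytic class, the appearance of Schur polynomials is due to Sato and to Segal and Wilson \cite{SW}. Take a chart. Choose a basis of $V$ whose elements vanish at $(x_*,t_*)$ to orders $d_1<\ldots<d_N$ in $x$, with $\partial^{d_i}f_i=1$ there. If $f\in V$ has order $d\ge n$, then $\tL f\in V$ has order $d-n$. So the $d_i$ encode an $n$-core.

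Give $x-x_*$ weight $1$ and $t-t_*$ weight $m$. By $f_t=\tilde Af$, the derivative $\partial_t^k\partial^jf_i$ is obtained from $f_i$ by a monic differential operator in $x$ of order $km+j$. At $(x_*,t_*)$ it is therefore $0$ if $km+j<d_i$, and $1$ if $km+j=d_i$. So the Taylor series of $f_i$ is $P_{d_i}$ plus terms of higher weight. Hence the Taylor series of $\tau$ is $s_\nu$ plus terms of weight greater than $|\nu|$. Taylor's formula and (\ref{eq:chart}) give the assertion.

Every $n$-core is realized by the chart $\tL=\partial^n$, $V=\mathop{\rm span}(P_{d_i})$. On a bounded time interval the poles of this rational solution stay in a compact set and its coefficients decay at infinity, so it is a bounded solution. \qed

\subsection{Proof of Corollary~\ref{cor:kdv}}

At a pole with number $k$ we have $|\nu|=k(k+1)/2$. The function $-2\partial_y^2\log s_\nu$ is the rational KdV solution with initial value $k(k+1)/y^2$. Its poles move along curves $y=as^{1/3}$. The leading terms of KdV force the coefficient at such a pole to be $2$, so the roots of $s_\nu(\cdot,\pm1)$ are simple. Exactly $[(k+1)/2]$ of them are real \cite[Statement~4]{GN1}; see also \cite{Ro}.

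Put $\tau_\varepsilon(y)=\varepsilon^{-|\nu|}\tau(x_*+\varepsilon y,t_*\pm\varepsilon^3)$. By Theorem~\ref{th:sing}, $\tau_\varepsilon\to s_\nu(\cdot,\pm1)$ in $C^\infty_{loc}$, and $\tau_\varepsilon$ has no zeros for $C\le|y|\le c/\varepsilon$. Near each real root of the limit, $\tau_\varepsilon$ has at most one zero, and that zero is simple.

It has at least one. Indeed, $u$ is real, so (\ref{eq:chart}) gives $(\arg\tau_\varepsilon)''=O(\varepsilon^2)$ away from zeros. If there were no zero, the argument would be almost constant near the root, whereas the limit changes sign.

So for small $t-t_*\ne0$ the pole is replaced by exactly $[(k+1)/2]$ poles with $k=1$. Therefore the contribution to $l$ of each cell of the net in Lemma~\ref{lem:net}, and likewise of a period, is locally constant in $t$. \qed

\subsection{Proof of Statement~\ref{st:sharp}}

Suppose that a solution exists on $[0,T]$; the other case is the same. By uniqueness it is periodic. Decrease $T$ so that $x=0$ is regular for $0\le t\le T$. Let $w_k^\pm=k^2+O(1)$ be the ends of the $k$-th gap of $-\partial^2+v$, and let $\Delta(w)$ be half the trace of its monodromy matrix. The equation $L_0\psi=z^2\psi$ corresponds to $w=-z^2-ic$. For large $k$, on the disc $|w-w_k^-|\le|c|/2$ we have $|\Re z|\asymp1/k$ and $|\Re z^3|\asymp k$.

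Consider the $t$-equation for the jet at $x=0$. In the frame $S$, with $M$ large, its matrix is $\diag(z^3,-z^3)+O(1/z)$. Extend the error term by zero outside $[0,T]$. By Lemma~\ref{lem:split}, a bounded change of frame, holomorphic in $z$, makes the matrix exactly diagonal.

In this frame the monodromy matrix is bounded for $0\le t\le T$, by Lemma~\ref{lem:normal}. Write its traceless part as $\left(\begin{smallmatrix}\alpha&\beta\\\beta'&-\alpha\end{smallmatrix}\right)$. Between $t=0$ and $t=T$ the entries $\beta,\beta'$ are multiplied by $\exp(\pm2Tz^3+O(1))$. So at $t=0$ one of them is exponentially small. On the disc we obtain
$$
\Delta^2-1=\alpha^2+O(e^{-\gamma k}),\qquad\gamma>0,
$$
with $\alpha$ holomorphic in $w$.

The classical estimate $\Delta=\cos\pi\sqrt w+O(1/k)$ and the minimum principle on $|w-k^2|\le k/2$ give
$$
|\Delta^2-1|\ge c_1k^{-2}|w-w_k^-|\,|w-w_k^+| .
$$
Let $l_k=w_k^+-w_k^-$ be the gap length; it tends to zero. If $l_k^2>Ck^2e^{-\gamma k}$ with a large $C$, then by Rouch\'e's theorem $\alpha^2$ has exactly one zero, counted with multiplicity, in $|w-w_k^+|<l_k/2$. This is impossible for a square. So the gap lengths decrease exponentially. By Trubowitz's theorem \cite{Tr}, a real periodic potential with exponentially decreasing gap lengths is real analytic. This contradicts the choice of $v$. \qed

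\begin{rem}
a) The flows commute. Condition {\rm(T)} for $m$ implies {\rm(T)} for $m'<m$. The construction of Appendix~3 applies without change to $\theta=xz+tz^m+t'z^{m'}$, since (\ref{eq:bdd}) still holds. It gives a bounded solution in each of the two times. In particular, the whole hierarchy acts on the real bounded s-meromorphic operators of each order.

b) We work with $C^\infty$ coefficients, and uniqueness is asserted among bounded solutions as defined above. Finite smoothness is not treated. The time must be real, because (\ref{eq:bdd}) fails otherwise. So the theorem does not cover the ``bad'' Boussinesq equation, which is linearly ill-posed.
\end{rem}

\end{document}
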